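\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Stable phase transitions in $\mathbf{R}^{3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that stable solutions in $\RR^3$ of the phase transition equation with potential $(1-u^2)^\alpha$, $0<\alpha\le 2$, are one-dimensional. No energy bound is assumed, and the free boundary is assumed to be regular only when $\alpha\le\frac23$.
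\end{abstract}

\maketitle

\section{Introduction}

Fix $\alpha\in(0,2]$ and let $W(u)=\frac12(1-u^2)^\alpha$. By a \emph{solution} we mean a function $u\in C^1(\RR^3;[-1,1])$ that is smooth in $\Omega=\{|u|<1\}$ and satisfies $\Delta u=W'(u)$ there. A solution is \emph{stable} if
\begin{equation}\label{eq:stable}
\int_\Omega |\nabla\psi|^2+W''(u)\psi^2\ge0
\end{equation}
for all $\psi\in C^\infty_c(\Omega)$. Our main result is the following.

\begin{theo}\label{theo:main}
If $\frac23<\alpha\le2$, every stable solution in $\RR^3$ is a function of one Euclidean variable.
\end{theo}

These potentials were studied by Caffarelli--C\'ordoba \cite{CC}. The case $\alpha=2$ is the Allen--Cahn equation and $\alpha=1$ is the double obstacle problem. For $\alpha<2$ the set $\partial\Omega$ is a free boundary of Alt--Phillips type \cite{AP}, and Theorem \ref{theo:main} assumes nothing about its regularity.

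The assertion that stable solutions are one-dimensional in low dimensions is known as the \emph{stable De Giorgi conjecture}. For $\alpha=2$ it was proven in $\RR^2$, and in $\RR^3$ under quadratic energy growth, in \cite{GG,AC}; minimizers were classified by Savin \cite{Savin}. Chan--Fern\'andez-Real--Figalli--Serra \cite[\S1.4]{CFFS} recorded that the conjecture in $\RR^3$ was open over the entire range $\alpha\in[0,2]$, and they settled the endpoint $\alpha=0$ (the step potential). Their proof rests on a classification of stable solutions of the one-phase Bernoulli problem, since extended to $\RR^4$ by Fern\'andez-Real--Serra \cite{FRS}. That route is closed for $\alpha$ near $1$ and above, where the one-phase problem has singular stable cones in $\RR^3$ (cf.\ \cite{SavinYu}).

For small $\alpha$ one must also allow variations that move the free boundary. Set
\[
\omega=(1-u^2)^{\alpha/2},\qquad z=\int_0^u(1-t^2)^{-\alpha/2}\,dt,\qquad p=1-|\nabla z|^2,\qquad b=-\omega\frac{d^2\omega}{du^2}.
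\]
Call a solution \emph{classical} if $\partial\Omega$ is locally a $C^{2,\beta}$ surface with $\Omega$ on one side, $z\in C^{2,\beta}_{\rm loc}(\overline\Omega)$ for some $\beta\in(0,1)$, and $|\nabla z|=1$ on $\partial\Omega$. Such a solution is \emph{stable up to the free boundary} if
\begin{equation}\label{eq:stable.bdry}
\int_U\omega^2bp\,\xi^2\le\int_U\omega^2|\nabla\xi|^2
\end{equation}
for each component $U$ of $\Omega$ and all $\xi\in C_c^\infty(\RR^3)$. This is the usual stability condition for Alt--Phillips problems (cf.\ \cite{KSP}). For $\xi$ supported in $U$ it is \eqref{eq:stable} with $\psi=\omega\xi$.

\begin{theo}\label{theo:small}
If $0<\alpha\le\frac23$, every classical solution in $\RR^3$ that is stable up to the free boundary is a function of one Euclidean variable.
\end{theo}

\begin{rema}
To our knowledge these results are new for every $\alpha\in(0,2)$. We believe that proofs for $\alpha=2$, also in higher dimensions, were announced during 2026. We have not been able to consult them and do not use them. We claim no priority for that case, and include it because it takes only one more section. We do not treat singular free boundaries when $\alpha\le\frac23$, and the method is restricted to $\RR^3$.
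\end{rema}

\subsection{Idea of the proof of Theorem \ref{theo:main}}
The obstacle is the lack of an energy bound. Chodosh--Li \cite{CL} overcame the analogous lack of a volume bound for stable minimal hypersurfaces in $\RR^4$. They rearranged stability until the Gauss curvature of auxiliary surfaces appeared, and they used a Green's function $G$ in place of the distance function. Their test functions have the form $|\nabla G|^{1/2}\chi(G)$, and their \emph{a priori} information is the bound $\int_{\{G=t\}}|\nabla G|^2=O(t)$. We use a test function and a bound of this form in one step, Proposition \ref{prop:Green}. Our auxiliary surface is not a level set but a weighted $\mu$-bubble in the sense of Gromov \cite{Gromov} (cf.\ \cite{SY,CL:soap}).

Write $m=d\omega/du$. Modica's inequality and the concavity of $\omega$ give
\[
W''(u)\le m^2-|\nabla m|,
\]
strictly unless $u$ is one-dimensional. Stability thus provides $\phi>0$ with $\Delta\phi<(m^2-|\nabla m|)\phi$. Consider local minimizers of
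\[
E\mapsto\int_{\partial E}\phi^2-2\int_E m\phi^2 .
\]
With the weight $\phi^2$, the mean curvature terms in the second variation cancel exactly, and $\Sigma=\partial E$ satisfies $-\Delta_\Sigma+K_\Sigma>0$ in the spectral sense. (The same exponent is critical for spectral Ricci bounds in dimension three \cite{ShenYe,APX}.)

The surface $\Sigma$ may run into the free boundary, so it need not be complete. We rule it out with the Green's function of $\Sigma$ and a weighted form of the test function above. The bound $O(t)$ is just enough for a logarithmic cutoff, and the argument closes when $\alpha>\frac23$.

It remains to find a minimizer with $\partial E\neq\emptyset$. For this we arrange that inserting a small piece of $E$ in one phase lowers the energy, and so does removing a small piece in the other. When $\alpha<2$ we do so by modifying $m$ on a compact set. When $\alpha=2$ we take $\phi$ to be a Green's potential of the stability operator, with sources deep in the two phases.

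\subsection{Organization of the paper}
Section \ref{sec:phase} collects properties of the function $z$. Section \ref{sec:Green} contains the Green's function argument on a surface, and Section \ref{sec:bubbles} applies it to weighted bubbles. Sections \ref{sec:pin.fb} and \ref{sec:pin.ac} show that the bubbles can be made non-trivial. The theorems are proven in Sections \ref{sec:proof.main} and \ref{sec:proof.small}. Appendix \ref{app:modica} proves the form of Modica's inequality that we need, and Appendix \ref{app:tools} states the results we quote.

\section{The phase function of a stable solution}\label{sec:phase}

The function $z$ takes values in $[-z_0,z_0]$, where $z_0=\int_0^1(1-t^2)^{-\alpha/2}dt$ is finite exactly when $\alpha<2$. Put $V=W''(u)$. Then
\[
m=-\alpha u(1-u^2)^{\frac\alpha2-1},\qquad b=\alpha(1-u^2)^{\alpha-2}\bigl(1+(1-\alpha)u^2\bigr)>0,
\]
and, as functions of $z$,
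\[
\frac{d\omega}{dz}=m\omega,\qquad \frac{dm}{dz}=-b,\qquad V=m^2-b .
\]
The equation and the Bochner formula give, in $\Omega$,
\begin{gather}
\Delta z=mp,\qquad \Delta\omega=(V+bp)\omega,\label{eq:z}\\
\Delta p+2m\nabla z\cdot\nabla p=2bp(1-p)-2|\nabla^2z|^2.\label{eq:p}
\end{gather}

For $\alpha<2$ put $d=z_0-|z|$ and $a=\frac{\alpha}{2-\alpha}$. Note that $\alpha>\frac23$ means $a>\frac12$. As $d\to0$, the quantities $\omega d^{-a}$, $|m|d$ and $bd^2$ are smooth functions of $d^{a+1}$, and
\begin{equation}\label{eq:asymp}
\omega\sim c\,d^{a},\qquad |m|\sim\frac ad,\qquad b\sim\frac a{d^2},\qquad d^2V\to a(a-1).
\end{equation}
For $\alpha=2$ we put $d\equiv1$. In that case the strong maximum principle shows that $\Omega=\RR^3$ unless $u\equiv\pm1$, and we discard these two solutions.

\begin{lemm}\label{lemm:dichotomy}
We have $p\ge0$, and $z$ is $1$-Lipschitz on $\RR^3$. On each component $U$ of $\Omega$ either $p>0$, or $U=\{|e\cdot x+t|<z_0\}$ and $z=e\cdot x+t$ for some unit vector $e$ and $t\in\RR$.
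\end{lemm}
\begin{proof}
The inequality $p\ge 0$ is Modica's \cite{Modica} if $\alpha=2$. If $\alpha<2$ it follows from Lemma \ref{lemm:modica}, because $b\ge\alpha\min\{1,2-\alpha\}$. The Lipschitz bound follows, as $z$ is continuous and $|z|=z_0$ off $\Omega$. By \eqref{eq:p} and the strong maximum principle, either $p>0$ on $U$ or $p\equiv0$ and $\nabla^2z\equiv0$ on $U$. In the second case $z=e\cdot x+t$, and $U$ is the whole slab since $|z|=z_0$ on $\partial U$.
\end{proof}

Call $U$ \emph{curved} if $p>0$ on it. Disjoint slabs are parallel, so both theorems reduce to showing that no component is curved. On a curved component,
\begin{equation}\label{eq:slack}
m^2-|\nabla m|-V=b(1-|\nabla z|)\ge\tfrac12bp>0 .
\end{equation}

\begin{lemm}\label{lemm:phases}
Under the hypotheses of either theorem, each component $U$ of $\Omega$ has $\sup_Uz=z_0$ and $\inf_Uz=-z_0$.
\end{lemm}
\begin{proof}
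By the symmetry $u\mapsto-u$, it suffices to exclude $z\le z_*<z_0$ on $U$. In that case $z=-z_0$ on $\partial U$. For $\alpha<2$ let $\chi_\delta$ be the function of $z+z_0$ that is $0$ below $\delta$, $1$ above $2\delta$, and linear in between. For $\alpha=2$ let $\chi_\delta=1$.

We first check \eqref{eq:stable.bdry}. It is assumed if $\alpha\le\frac23$, and it follows from \eqref{eq:stable} and \eqref{eq:z} if $\alpha=2$. For $\frac23<\alpha<2$ it holds with $\chi_\delta\xi$ in place of $\xi$. Let $\Phi$ be the primitive of $\chi_\delta$ in $z$ that vanishes at $-z_0$, and let $0\le\eta\in C_c^\infty(\RR^3)$. Since $\Delta z=mp$ is bounded below on $U$,
\[
\frac1\delta\int_{U\cap\{\delta<z+z_0<2\delta\}}\eta|\nabla z|^2=\int_U\Phi\Delta\eta-\eta\chi_\delta\Delta z\le C(\eta).
\]
Hence $\int_U\omega^2\xi^2|\nabla\chi_\delta|^2=O(\delta^{2a-1})\to0$, and \eqref{eq:stable.bdry} follows.

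Now let $J(z)=\int_{-z_0}^z\omega^2\,dz$. On $(-z_0,z_*]$ we have $J\le C\omega^2$, and $Jm/\omega^2$ has a positive limit at $-z_0$. Away from $-z_0$, the function $b$ is bounded below and $Jm/\omega^2$ is bounded. Therefore
\[
\Div(J\nabla z)=\omega^2(1-p)+Jmp\ge c\,\omega^2-C\omega^2bp .
\]
Multiply by $\chi_\delta\xi^2$ and integrate by parts. The term containing $\nabla\chi_\delta$ has a favorable sign. Letting $\delta\to0$ and using \eqref{eq:stable.bdry},
\[
\int_U\omega^2\xi^2\le C\int_U\omega^2\bigl(|\nabla\xi|^2+|\xi||\nabla\xi|\bigr).
\]
As $\omega\le1$, we may take $\xi=e^{-\eps|x|}$ by approximation. This is a contradiction for small $\eps$.
\end{proof}

\section{The Green's function on an incomplete surface}\label{sec:Green}

The next result plays the role of the theorems on $-\Delta+cK$ in \cite{FCS,Castillon}. We prove it by the method of \cite{CL}. Write $K_-=\max\{-K,0\}$.

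\begin{prop}\label{prop:Green}
There is no Riemannian surface $\Sigma$ without boundary that carries smooth functions $\sigma,\cV$ such that, for some constants $\kappa>1$ and $C_0$,
\begin{enumerate}
\item $\int_\Sigma\cV\psi^2\le\int_\Sigma|\nabla\psi|^2$ for all $\psi\in C_c^\infty(\Sigma)$,
\item $q_0:=\cV-\frac12K_--\frac\kappa4|\nabla\sigma|^2>0$, and
\item for each $x$, the geodesic ball of radius $e^{\sigma(x)}/C_0$ about $x$ is relatively compact, and $K\ge-C_0e^{-2\sigma(x)}$ on it.
\end{enumerate}
\end{prop}
\begin{proof}
The hypotheses pass to the universal cover of a component (Proposition \ref{prop:FCS}), so assume that $\Sigma$ is simply connected. If $\Sigma$ is conformally a sphere or a plane, there are $\psi_k\to1$ with $\int|\nabla\psi_k|^2\to0$. This contradicts (1), because $\cV>0$.

Otherwise the metric is $\lambda^2|d\zeta|^2$ on the unit disk, and the Green's function is $G=-\log|\zeta|$. By (3), the gradient estimate of Proposition \ref{prop:CY} applies to the positive harmonic functions $1-\operatorname{Re}(e^{i\theta}\zeta)$. It gives $e^\sigma\lambda^{-1}\le C(1-|\zeta|)$, so $e^\sigma|\nabla G|\le CG$ on $\{G\le1\}$. Since $\int_{\{G=t\}}|\nabla G|=2\pi$, we obtain
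\begin{equation}\label{eq:F}
F(t):=\int_{\{G=t\}}e^\sigma|\nabla G|^2\le Ct\qquad(0<t\le1).
\end{equation}

Consider the smooth function $f=(e^{\sigma-G}|\nabla G|)^{1/2}=(e^\sigma/\lambda)^{1/2}$. It satisfies $K=\Delta(2\log f-\sigma)$. For $\psi=f\xi$ with $\xi$ compactly supported, integration by parts gives
\[
-\frac12\int K\psi^2=\int\psi\nabla\psi\cdot\nabla(2\log f-\sigma)=\int2|\nabla\psi|^2-2f\nabla\psi\cdot\nabla\xi-\psi\nabla\psi\cdot\nabla\sigma .
\]
Insert this in (1) and (2). Using $\psi\nabla\psi\cdot\nabla\sigma\le\kappa^{-1}|\nabla\psi|^2+\frac\kappa4\psi^2|\nabla\sigma|^2$, we find
\[
\int q_0f^2\xi^2\le\int-(1-\kappa^{-1})|\nabla\psi|^2+2f\nabla\psi\cdot\nabla\xi\le\frac{\kappa}{\kappa-1}\int f^2|\nabla\xi|^2 .
\]
Take $\xi=\chi(G)$, where $\chi=0$ on $(0,\eps^2]$, $\chi(t)=\log(t/\eps^2)/|\log\eps|$ on $[\eps^2,\eps]$, and $\chi=1$ on $[\eps,\infty]$. The co-area formula and \eqref{eq:F} yield
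\[
\int_{\{G\ge\eps\}}q_0f^2\le C\int_{\eps^2}^\eps\chi'(t)^2F(t)\,dt\le\frac C{|\log\eps|}.
\]
Letting $\eps\to0$ contradicts $q_0>0$.
\end{proof}

\section{Weighted bubbles and stability}\label{sec:bubbles}

Fix a curved component $U$.

\begin{defi}\label{defi:pinned}
A pair $(\phi,h)$ of smooth functions on $U$ is \emph{admissible} if $\phi>0$, $h=m$ outside a compact subset of $U$, and
\[
\Delta\phi<(h^2-|\nabla h|)\phi .
\]
It is \emph{pinned at $\pm1$} if some Lipschitz domain $B_\pm\Subset U$ satisfies
\[
\int_{\partial B_\pm}\phi^2\pm2\int_{B_\pm}h\phi^2<0 .
\]
\end{defi}

For sets of locally finite perimeter in $U$ we consider
\[
\cA(E)=\int_{\partial^*E}\phi^2-2\int_Eh\phi^2 .
\]
We call $E$ a \emph{local minimizer} if no modification on a compact subset of $U$ decreases $\cA$. Its boundary in $U$ is then a smooth surface (Proposition \ref{prop:GMT}). Let $n$ be the outward unit normal, $H=\Div n$, and $A$ the second fundamental form, with trace-free part $\mathring A$. The first variation shows that
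\begin{equation}\label{eq:EL}
\cE:=H+2\partial_n\log\phi-2h
\end{equation}
vanishes on this surface.

\begin{lemm}\label{lemm:second.var}
Let $(\phi,h)$ be admissible and let $\Sigma$ be a smooth stable critical surface of $\cA$. Then, for all $\psi\in C_c^\infty(\Sigma)$,
\[
\int_\Sigma\bigl(\tfrac12|\mathring A|^2+q\bigr)\psi^2\le\int_\Sigma|\nabla\psi|^2,\qquad q:=h^2+\partial_nh-\frac{\Delta\phi}{\phi}>0 .
\]
Moreover $\frac12|\mathring A|^2\ge K_-$.
\end{lemm}
\begin{proof}
Let $w=\log\phi$. The second variation with normal speed $\eta$ gives
\[
0\le\int_\Sigma\phi^2\Bigl(|\nabla^\Sigma\eta|^2+\bigl(-|A|^2+2\nabla^2w(n,n)-2\partial_nh\bigr)\eta^2\Bigr).
\]
We have
\[
\nabla^2w(n,n)=\frac{\Delta\phi}\phi-|\nabla^\Sigma w|^2-\Delta_\Sigma w-(\partial_nw)^2-H\partial_nw .
\]
By \eqref{eq:EL}, $\partial_nw=h-\frac12H$, so $(\partial_nw)^2+H\partial_nw=h^2-\frac14H^2$. Since $|A|^2-\frac12H^2=|\mathring A|^2$, the coefficient of $\eta^2$ equals
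\[
-|\mathring A|^2-2q-2|\nabla^\Sigma w|^2-2\Delta_\Sigma w .
\]
Take $\eta=\psi/\phi$ and integrate the last term by parts. With all gradients taken on $\Sigma$,
\[
\int_\Sigma(|\mathring A|^2+2q)\psi^2\le\int_\Sigma|\nabla\psi|^2+2\psi\nabla\psi\cdot\nabla w-\psi^2|\nabla w|^2\le2\int_\Sigma|\nabla\psi|^2 .
\]
Admissibility gives $q>0$. The last assertion follows from the Gauss equation $K=\frac14H^2-\frac12|\mathring A|^2$.
\end{proof}

Set $\tilde V=V$ if $\alpha<2$, and $\tilde V=V+\frac12\omega p$ if $\alpha=2$.

\begin{prop}\label{prop:no.pin}
Let $\frac23<\alpha\le2$. Suppose that $(\phi,h)$ is admissible and that $\Delta\phi=\tilde V\phi$ outside a compact subset of $U$. Then $(\phi,h)$ is not pinned at both $+1$ and $-1$.
\end{prop}
\begin{proof}
Suppose it is. Minimize $\cA$ among subsets of $U_k$, where $U_k\Subset U$ is an exhaustion. A subsequence of the minimizers converges to a local minimizer $E$. It is not empty, since adding $B_-$ to the empty set decreases $\cA$. It is not $U$, since removing $B_+$ from $U$ decreases $\cA$. As $U$ is connected, $\Sigma=\partial E\cap U$ is a non-empty smooth surface, closed in $U$.

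For $x\in U$ the ball $B_{d(x)/2}(x)$ is compactly contained in $U$, and $d$ is comparable to $d(x)$ on it. We have $|\tilde V|\le Cd^{-2}$ and $|\nabla\tilde V|\le Cd^{-3}$. (For $\alpha=2$ this uses interior estimates for \eqref{eq:z}.) The Harnack inequality and Schauder estimates then give
\[
|\nabla\log\phi|+|h|\le Cd^{-1},\qquad|\nabla^2\log\phi|+|\nabla h|\le Cd^{-2}.
\]
By Proposition \ref{prop:GMT}, $|A|\le C/d$ on $\Sigma$.

We now apply Proposition \ref{prop:Green} with $\cV=\frac12|\mathring A|^2+q$. Condition (1) is Lemma \ref{lemm:second.var}. If $\alpha=2$, conditions (2) and (3) hold with $\sigma=0$.

If $\alpha<2$, fix $\kappa\in(1,2a)$. By \eqref{eq:asymp} there is $d_1>0$ such that on $\{d\le d_1\}$ we have $h=m$, $\Delta\phi=V\phi$ and $b\ge\kappa/(2d^2)$. On this set
\[
q=b(1-\partial_nz)\ge\tfrac12b\bigl(1-(\partial_nz)^2\bigr)=\tfrac12bp+\tfrac12b|\nabla^\Sigma z|^2>\tfrac\kappa4|\nabla^\Sigma\log d|^2 .
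\]
Let $\sigma$ be a smooth function of $d$ that equals $\log d$ for $d\le d_1/2$, is constant for $d\ge d_1$, and has $0\le\sigma'\le1/d$. Then (2) holds. Condition (3) holds because $e^\sigma\le Cd$. In both cases we contradict Proposition \ref{prop:Green}.
\end{proof}

\section{Pinning near the free boundary}\label{sec:pin.fb}

In this section $\alpha<2$ and $U$ is curved, with $\sup_Uz=z_0$. We fix $\phi>0$ on $U$ with $\Delta\phi=(V-\lambda_0)\phi$ for a constant $\lambda_0\ge0$. By \eqref{eq:slack}, the pair $(\phi,m)$ is admissible. On $\{z>0\}$ we regard $\omega$, $M=|m|$, $b$ and $V$ as functions of $d$, so that $M'=-b$ and $\omega'=M\omega$.

There are two cases, according to whether $u$ takes the value $1$ on $\partial U$.

\begin{lemm}\label{lemm:attained}
Suppose that $\alpha>\frac23$ and that $u(x_1)=1$ for some $x_1\in\partial U$. Then $m$ can be modified on a compact subset of $U\cap\{z>0\}$ to a function $h$ for which $(\phi,h)$ is admissible and pinned at $+1$.
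\end{lemm}
\begin{proof}
Let $r=|x-x_1|$ and $r_0=z_0/2$. On $U\cap\{r\le r_0\}$ we have $z>0$. We also have $d<r$ there, since $z$ is $1$-Lipschitz and $|\nabla z|<1$ in $U$. By compactness there are $\eps_0>0$ and $r_1\in(r_0-\eps_0/2,r_0)$ with
\[
d\le r_0-\eps_0\quad\text{on }\overline U\cap\{r_1\le r\le r_0\}.
\]
We claim that for some $\eps>0$ there is a smooth positive function $k(r)$ on $(\eps,r_0]$ such that
\begin{enumerate}
\item $k(r)\to\infty$ as $r\to\eps$,
\item $k(r)<M(r_0-\eps_0)$ for $r_1\le r\le r_0$, and
\item $k^2-|k'|>V(d)$ at each point of $U\cap\{\eps<r\le r_0\}$ where $k(r)\ge M(d)$.
\end{enumerate}
With $y=1-u^2$, which increases with $d$, we have
\[
V=\alpha(2\alpha-2)y^{\alpha-2}-\alpha(2\alpha-1)y^{\alpha-1}.
\]

If $\alpha\ge1$, then $V$ is non-increasing in $d$. Take $k(r)=M(\tau)$, where $\tau=(1-\eps)(r-\eps)$. Then (1) holds, and so does (2) for small $\eps$. Where $k\ge M(d)$ we have $\tau\le d$, and hence
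\[
k^2-|k'|=V(\tau)+\eps b(\tau)>V(d).
\]

If $\frac23<\alpha<1$, then $V$ is negative and strictly increasing in $d$. Take
\[
k(r)=M(r)+\Bigl(\omega(r)^2\int_\eps^r\omega^{-2}\Bigr)^{-1}.
\]
This is the logarithmic derivative of a solution of $\psi''=V\psi$, so $k'=V(r)-k^2<0$. Thus $k^2-|k'|=V(r)>V(d)$, which is (3), and (1) is clear. Since $2a>1$, the integral diverges as $\eps\to0$. So $k\to M$ uniformly on $[r_1,r_0]$, which gives (2). This proves the claim.

Set $k=\infty$ for $r\le\eps$. For a large constant $\Lambda$ define
\[
h=-\max\{M(d),\min\{k(r),\Lambda\}\}\quad\text{on }U\cap\{r\le r_0\},
\]
and $h=m$ elsewhere. This function is locally Lipschitz. By (2), it equals $m$ outside the compact set $U\cap\{r\le r_1,\ M(d)\le\Lambda\}$.

Near that set, $h^2-|\nabla h|-V$ has a positive lower bound almost everywhere. This follows from \eqref{eq:slack}, from (3), and from $\Lambda^2-V\ge b$ where $M\le\Lambda$. We may therefore mollify $h$ there and keep the strict inequality. Finally, fix a ball $B_+\Subset U\cap\{r<\eps\}$. On it $h\le1-\Lambda$, so the pair is pinned at $+1$ once $\Lambda$ is large.
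\end{proof}

\begin{lemm}\label{lemm:ridge}
Suppose that $0<\alpha<2$ and that $u\neq1$ on $\partial U$. Then the conclusion of Lemma \ref{lemm:attained} holds.
\end{lemm}
\begin{proof}
Let $\hat d=z_0-z$ on $U$ and $\hat d=2z_0$ off $U$. This is a positive $1$-Lipschitz function with infimum $0$. Choose $y_j$ with $\hat d(y_j)\to0$, and let $x_j$ minimize $\hat d(x)+j^{-1}|x-y_j|$. Then $r_j=\hat d(x_j)\to0$. The functions $D_j(x)=r_j^{-1}\hat d(x_j+r_jx)$ satisfy $D_j(0)=1$ and $D_j\ge1-|x|/j$.

By \eqref{eq:z}, \eqref{eq:asymp} and interior estimates, a subsequence converges in $C^2_{\rm loc}(\RR^3)$ to a smooth function $D$ with
\[
D\ge D(0)=1,\qquad|\nabla D|\le1,\qquad\Delta D=\frac aD(1-|\nabla D|^2).
\]
By the Harnack inequality we may also assume that $\phi(x_j+r_jx)/\phi(x_j)$ converges locally uniformly to some $\phi_\infty>0$.

\begin{proof}[Claim]\renewcommand{\qedsymbol}{}
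$|\nabla D|^2\le1-D^{-2a}$.
\end{proof}
Indeed, $v=D^{a+1}/(a+1)$ solves $\Delta v=aD^{a-1}=\varpi\varpi'(v)$, where $\varpi(v)=(D^{2a}-1)^{1/2}$. One computes
\[
-\varpi\varpi''=D^{-2}\Bigl(\frac{a^2}{D^{2a}-1}+a\Bigr)\ge aD^{-2}.
\]
As $|\nabla v|\le D^a$, the function $D$ is bounded on $\{|\nabla v|>(1+\delta)\varpi\}$. So the claim follows from Lemma \ref{lemm:modica}.

For $\lambda\in[0,1]$ set $S_\lambda=(1-\lambda D^{-2a})^{1/2}$ and $k_\lambda=a/(DS_\lambda)$. A direct computation gives, for $\lambda<1$,
\[
k_\lambda^2-|\partial_Dk_\lambda|S_\lambda=\frac{a(a-1)}{D^2},\qquad|\partial_Dk_\lambda|\ge\frac a{D^2},\qquad\partial_\lambda k_\lambda=\frac{a}{2D^{2a+1}S_\lambda^3}.
\]
By the claim, $S_\lambda-|\nabla D|\ge\frac12(1-\lambda)D^{-2a}$.

Given $\lambda_1\in(0,1)$, choose $\lambda\in C_c^\infty(\RR^3;[0,\lambda_1])$ with $\lambda=\lambda_1$ on $B_1$ and $|\nabla\lambda|\le(1-\lambda_1)^3/(1+|x|)$. This is possible because $\int^\infty dr/(1+r)=\infty$. Since $D\le1+|x|$ and $S_\lambda^2\ge1-\lambda_1$, the function $k=k_{\lambda(x)}$ satisfies
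\begin{equation}\label{eq:k}
k^2-|\nabla k|-\frac{a(a-1)}{D^2}\ge\frac{a}{2D^{2a+2}}\Bigl((1-\lambda_1)-(1-\lambda_1)^{3/2}\Bigr)>0 .
\end{equation}

Next, $D=1+\frac12x\cdot Qx+o(|x|^2)$ with $Q\ge0$ and $\operatorname{tr}Q=a$. Hence $rk_1(rx)\to(a/x\cdot Qx)^{1/2}$ as $r\to0$. By Jensen's inequality, this limit has mean at least $\sqrt3/\rho$ on the sphere $|x|=\rho$. Fatou's lemma gives
\[
\liminf_{r\to0}\frac2{r^2}\int_{B_r}k_1\phi_\infty^2\ge4\sqrt3\pi>4\pi=\lim_{r\to0}\frac1{r^2}\int_{\partial B_r}\phi_\infty^2 .
\]
By monotone convergence we can fix $r<1$, and then $\lambda_1$, so that
\begin{equation}\label{eq:k.pin}
\int_{\partial B_r}\phi_\infty^2<2\int_{B_r}k\phi_\infty^2 .
\end{equation}

Define $h(x_j+r_jx)=m\cdot(1-\lambda(x)D_j(x)^{-2a})^{-1/2}$ for $x$ in the support of $\lambda$, and $h=m$ elsewhere. Then $-r_jh(x_j+r_jx)\to k$ in $C^1_{\rm loc}$. For large $j$, \eqref{eq:k} and \eqref{eq:asymp} show that $(\phi,h)$ is admissible, and \eqref{eq:k.pin} shows that it is pinned at $+1$.
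\end{proof}

\section{Pinning with the Green's function of the stability operator}\label{sec:pin.ac}

In this section $\alpha=2$ and $U=\RR^3$ is curved. Thus $u=\tanh z$, $m=-2u$, $b=2\omega$ and $V=4-6\omega$. Put $P=\omega p>0$, so that $\tilde V=V+\frac12P$. By \eqref{eq:z} and \eqref{eq:p},
\begin{equation}\label{eq:P}
\Delta P\le(m^2+b)P\le4P .
\end{equation}
Let $Y(x)=e^{-2|x|}/(4\pi|x|)$ be the Green's function of $-\Delta+4$. The following quantity measures how much the interface affects the Green's function of $-\Delta+\tilde V$ near a point $x$:
\[
I(x)=\int_{\RR^3}\frac{\omega(y)^2}{P(y)}\,\frac{e^{-4|y-x|}}{(1+|y-x|)^2}\,dy .
\]

\begin{lemm}\label{lemm:I}
There are points $x_j^\pm$ with $z(x_j^\pm)\to\pm\infty$ and $I(x_j^\pm)\to0$.
\end{lemm}
\begin{proof}
By symmetry we only construct $x_j=x_j^+$. Let $\theta_*=\limsup_{|x|\to\infty}z(x)/|x|\le1$.

\emph{Case 1: $\theta_*<1$.} Fix $\theta\in(0,1)$ with $\theta>\theta_*$. By Lemma \ref{lemm:phases} there are $y_j$ with $z(y_j)\to\infty$. Let $x_j$ maximize $z(x)-\theta|x-y_j|$. Then $z(x_j)\to\infty$ and $|\nabla z(x_j)|\le\theta$. Write $\omega_j=\omega(x_j)$.

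Along a subsequence, $(1-u(x_j+x))/(1-u(x_j))$ converges in $C^2_{\rm loc}$ to a positive solution $v$ of $\Delta v=4v$ with $v(0)=1$ and $|\nabla v(0)|\le2\theta$. By Proposition \ref{prop:Herglotz}, $v=\int_{S^2}e^{2e\cdot x}d\mu(e)$ for a probability measure $\mu$ with $|\int e\,d\mu|\le\theta$. Locally uniformly,
\[
\frac{P(x_j+x)}{\omega_j}\to v-\frac{|\nabla v|^2}{4v}=\frac1v\iint(1-e\cdot e')e^{2(e+e')\cdot x}\,d\mu(e')\,d\mu(e)\ge(1-\theta)e^{-2|x|}.
\]
The last inequality comes from using $e^{2e'\cdot x}\ge e^{-2|x|}$ in the inner integral.

Fix $R>1$. The contribution of $B_R(x_j)$ to $I(x_j)$ is at most $C(R)\omega_j\to0$. For large $j$ we have $P\ge\frac12(1-\theta)\omega_je^{-2R}$ on $\partial B_R(x_j)$. By \eqref{eq:P} and the maximum principle,
\[
P(y)\ge cR\,\omega_jY(y-x_j)\quad\text{for }|y-x_j|\ge R,
\]
with $c=c(\theta)>0$. On the other hand,
\[
(4-\Delta)(1-u)=2(1-u)^2(2+u)\ge\tfrac12\omega^2,
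\]
so $(Y*\omega^2)(x_j)\le2(1-u(x_j))\le2\omega_j$. Thus $\limsup_jI(x_j)\le C/R$. As $R$ is arbitrary, $I(x_j)\to0$.

\emph{Case 2: $\theta_*=1$.} Choose $x_j$ with $T_j=|x_j|\to\infty$ and $z(2x_j)=(2-o(1))T_j$. Then $z(x_j)\to\infty$, and
\[
|z(y)|\ge(2T_j-|y-2x_j|)_+-o(T_j).
\]
We have $\omega\le4e^{-2|z|}$. By \eqref{eq:P} we also have $P(y)\ge ce^{-2|y|}/(1+|y|)$. So the integrand of $I(x_j)$ is at most $C(1+|y|)e^{-2N(y)+o(T_j)}$, where
\[
N(y)=2(2T_j-|y-2x_j|)_++2|y-x_j|-|y| .
\]
It suffices to show that $N(y)\ge c(T_j+|y|)$. By scaling assume $T_j=1$. Since $N\ge|y|-2$, it is enough to check that $N>0$ everywhere.

Suppose $N(y)\le0$ and let $\rho=|y-x_j|$. From $2\rho\le|y|\le1+\rho$ we get $\rho\le1$. Then $(2-|y-2x_j|)_+\ge1-\rho$, so $|y|\ge2$. This forces $y=2x_j$, but $N(2x_j)=4$.
\end{proof}

\begin{prop}\label{prop:pin.ac}
There is $\phi>0$ with $\Delta\phi=\tilde V\phi$ outside a compact set, such that $(\phi,m)$ is admissible and pinned at both $+1$ and $-1$.
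\end{prop}
\begin{proof}
We first find $0\le f_0\in C_c^\infty(\RR^3)$ and a cylinder $B$ such that
\begin{equation}\label{eq:valley}
\int_{\partial B}(Y*f_0)^2<4\int_B(Y*f_0)^2 .
\end{equation}
Since
\[
2\cosh^22-4\int_{-1}^1\cosh^2(2t)\,dt=e^{-4}-3<0,
\]
this inequality holds with $\cosh 2x_3$ in place of $Y*f_0$ on $B=\{|x'|<\rho,\ |x_3|<1\}$, for a large $\rho$. Let $f_0$ be the product of an even bump function of $x_3$, supported in $\{|x_3|>1\}$, with a cutoff in $x'$. As the cutoff tends to $1$, $Y*f_0$ converges uniformly on $B$ to a positive multiple of $\cosh2x_3$. This gives \eqref{eq:valley}.

Put $f=f_0(\cdot-x_j^+)+f_0(\cdot-x_j^-)$ and $\Psi=Y*f$. Then $\int f\Psi$ is bounded in $j$, and Lemma \ref{lemm:I} gives
\[
I_j:=\int\omega^2\Psi^2/P\le C\bigl(I(x_j^+)+I(x_j^-)\bigr)\to0 .
\]
By stability, the problem $(-\Delta+\tilde V)\phi_R=f$ in $B_R$, $\phi_R=0$ on $\partial B_R$, has a non-negative solution, which increases with $R$. Again by stability,
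\[
\mathsf e_R:=\int f\phi_R=\int|\nabla\phi_R|^2+\tilde V\phi_R^2\ge\frac12\int P\phi_R^2 .
\]
Since $0\le4-\tilde V\le6\omega$, the maximum principle gives $\phi_R\le\Psi+6\,Y*(\omega\phi_R)$. Multiplying by $f$ and using the Cauchy--Schwarz inequality,
\[
\mathsf e_R\le\int f\Psi+6\int\omega\Psi\phi_R\le\int f\Psi+6(2\mathsf e_RI_j)^{1/2}.
\]
The last term can be absorbed, so $\mathsf e_R$ is bounded independently of $R$ and of large $j$. By the Harnack inequality, $\phi_R$ converges as $R\to\infty$ to a solution $\phi$ of $(-\Delta+\tilde V)\phi=f$. We have $\phi\ge\Psi>0$ because $\tilde V\le4$. Moreover,
\[
\int f(\phi-\Psi)\le CI_j^{1/2}\to0 .
\]

The right side of $(-\Delta+\tilde V)(\phi-\Psi)=(4-\tilde V)\Psi$ tends to zero uniformly on balls of fixed radius about $x_j^\pm$. The Harnack inequality then shows that $\phi-\Psi\to0$ on such balls. Since $|x_j^+-x_j^-|\to\infty$, we find
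\[
\phi(x_j^\pm+\cdot)\to Y*f_0,\qquad m(x_j^\pm+\cdot)\to\mp2
\]
locally uniformly. By \eqref{eq:valley}, the pair $(\phi,m)$ is pinned at $\pm1$ for large $j$, with $B_\pm=x_j^\pm+B$. It is admissible because \eqref{eq:slack} gives $m^2-|\nabla m|\ge V+P>\tilde V$.
\end{proof}

\section{Proof of Theorem \ref{theo:main}}\label{sec:proof.main}

Suppose that $\Omega$ has a curved component $U$. If $\alpha=2$, Proposition \ref{prop:pin.ac} contradicts Proposition \ref{prop:no.pin}.

If $\frac23<\alpha<2$, stability and Proposition \ref{prop:FCS} give $\phi>0$ on $U$ with $\Delta\phi=V\phi$. By Lemma \ref{lemm:phases}, either Lemma \ref{lemm:attained} or Lemma \ref{lemm:ridge} applies to $u$, and the same is true for $-u$. The two modifications of $m$ take place in $\{z>0\}$ and in $\{z<0\}$, so they can be made together. The resulting pair is admissible and pinned at both $+1$ and $-1$. This again contradicts Proposition \ref{prop:no.pin}.

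So no component is curved, and Lemma \ref{lemm:dichotomy} completes the proof. \qed

\section{Proof of Theorem \ref{theo:small}}\label{sec:proof.small}

Suppose that $U$ is a curved component. For $a\le\frac12$ we cannot apply Proposition \ref{prop:Green}. We show instead that the free boundary is a barrier, so that the bubble is complete. On $\partial U$ we have $p=0$, and we put $p_1=\nabla d\cdot\nabla p$.

\begin{lemm}\label{lemm:hopf}
We have $p_1>0$ on $\partial U$.
\end{lemm}
\begin{proof}
Near $x_0\in\partial U$, let $\cL=\Delta+2|m|\nabla d\cdot\nabla-2b(1-p)$. By \eqref{eq:p}, $\cL p\le0$. By \eqref{eq:z} and the expansions in Section \ref{sec:phase},
\[
\cL d=O(1),\qquad\cL(d|x-x_0|^2)=O(1),\qquad\cL d^{3/2}=\bigl(\tfrac34+a+o(1)\bigr)d^{-1/2}.
\]
Fix a small $r$ and let $\psi=d(1+d^{1/2}-2r^{-2}|x-x_0|^2)$. Then $\cL\psi>0$ on $U\cap B_r(x_0)\cap\{d<\delta\}$ for small $\delta$. On the boundary of this set, $p\ge\eps\psi$ for small $\eps>0$. The maximum principle gives $p\ge\eps\psi$ inside, so $p_1(x_0)\ge\eps$.
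\end{proof}

\begin{lemm}\label{lemm:weight}
There are $\lambda_0\ge0$ and a positive $w\in C^1(\overline U)$ such that $\phi=\omega w$ solves $\Delta\phi=(V-\lambda_0)\phi$ in $U$, and $\nabla d\cdot\nabla\log w=-\frac12p_1$ on $\partial U$.
\end{lemm}
\begin{proof}
Fix $x_0\in U$ and let $U_k$ be the component of $U\cap B_k(x_0)$ containing $x_0$. Consider the form $\int\omega^2(|\nabla\xi|^2-bp\,\xi^2)$ on $L^2(U_k,\omega^2dx)$, with the Dirichlet condition on $\partial B_k(x_0)$ only. Let $w_k$ be its first eigenfunction, normalized by $w_k(x_0)=1$. By \eqref{eq:stable.bdry}, the eigenvalues $\lambda_k$ decrease to some $\lambda_0\ge0$.

Near $\partial U$ put $\nu=\nabla z/|\nabla z|$. The Bochner formula gives $\Delta|\nabla u|=(V+|\nabla\nu|^2)|\nabla u|$. Hence $\tilde w_k=w_k/|\nabla z|$ solves
\[
\Div(|\nabla u|^2\nabla\tilde w_k)+(|\nabla\nu|^2+\lambda_k)|\nabla u|^2\tilde w_k=0 .
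\]
It satisfies the natural boundary condition, because $\omega$ vanishes on $\partial U$. The weight $|\nabla u|^2$ is $d^{2a}$ times a positive H\"older function, and $|\nabla\nu|^2$ is H\"older.

Proposition \ref{prop:degenerate} applies in coordinates that include $d$. Together with interior estimates, it shows that a subsequence of $w_k$ converges to a positive $w\in C^1(\overline U)$, with $\nabla d\cdot\nabla(w/|\nabla z|)=0$ on $\partial U$. Since $|\nabla z|^2=1-p$, this is the stated boundary condition. The equation for $\phi$ follows from \eqref{eq:z}.
\end{proof}

Fix this $\phi$. For each of the values $\pm1$ that $u$ does not take on $\partial U$, modify $m$ by Lemmas \ref{lemm:phases} and \ref{lemm:ridge}. Call the resulting admissible pair $(\phi,h)$.

Consider a surface $\{d=\delta(x)\}$ close to $\partial U\cap\{u=1\}$, where $\delta$ is smooth, positive and small in $C^2$. Orient it by the normal $n$ pointing towards the free boundary. There $h=m$, so \eqref{eq:EL} reads
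\[
\cE=H+2\partial_n\log w+2|m|(1-\partial_nz).
\]
Let $\delta\to0$ in $C^2$. Locally uniformly along $\partial U$,
\begin{gather*}
H\to\Delta z-\nabla^2z(n,n)=-ap_1-\tfrac12p_1,\qquad2\partial_n\log w\to p_1,\\
2|m|(1-\partial_nz)\ge|m|p\to ap_1 .
\end{gather*}
Thus $\liminf\cE\ge\frac12p_1>0$, by Lemma \ref{lemm:hopf}. The symmetric statement holds near $\partial U\cap\{u=-1\}$.

Using a partition of unity, choose a smooth $\delta>0$ on $\RR^3$ that is locally so small in $C^2$ that the following hold. The set $U\cap\{d<\delta\}$ consists of collars $N_\pm$ (possibly empty) of $\partial U\cap\{u=\pm1\}$. Their closures avoid the compact sets used in the pinning. Finally, $\pm\cE>0$ on $\partial N_\pm\cap U$, where the normal points into $N_+$ and out of $N_-$.

Minimize $\cA$ on an exhaustion among sets with $N_-\subset E\subset U\setminus N_+$, and pass to a limit $E$. Then $E\ne\emptyset$, either because $N_-\neq\emptyset$ or because the pair is pinned at $-1$. Likewise $E\ne U$. The two obstacles are strict barriers, so by the maximum principle $\Sigma=\partial E\cap U$ does not touch them. Hence $\Sigma$ is a non-empty, smooth, stable critical surface. It is closed in $\RR^3$, and therefore complete.

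By Lemma \ref{lemm:second.var}, we have $\int_\Sigma(K_-+q)\psi^2\le\int_\Sigma|\nabla\psi|^2$ with $q>0$. By Proposition \ref{prop:FCS}, the inequality in that lemma lifts to the universal cover of a component of $\Sigma$, and this cover is conformally a plane or a sphere. Taking $\psi_k\to1$ with $\int|\nabla\psi_k|^2\to0$ contradicts $q>0$. So no component is curved. \qed

\appendix

\section{Modica's inequality}\label{app:modica}

The following is a variant of the estimates in \cite{Modica,CGS}. It needs no regularity of the free boundary.

\begin{lemm}\label{lemm:modica}
Let $\varpi\ge0$ be continuous on a closed interval $\mathcal I$, and smooth and positive with $\varpi''<0$ in its interior. Let $v\in C^1(\RR^3;\mathcal I)$ be a smooth solution of $\Delta v=\varpi\varpi'(v)$ wherever $v$ lies in the interior of $\mathcal I$. Suppose that for each $\delta>0$ there is $b_\delta>0$ with $-\varpi\varpi''(v)\ge b_\delta$ on $\{|\nabla v|>(1+\delta)\varpi(v)\}$. Then $|\nabla v|\le\varpi(v)$.
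\end{lemm}
\begin{proof}
Fix $c,\delta>0$. Put $\varpi_c=\varpi+c$, $y=|\nabla v|/\varpi_c(v)$ and $\Theta=y^2-(1+\delta)^2$. These are continuous on $\RR^3$. Where $\Theta>0$ we have $\nabla v\ne0$, so $v$ lies in the interior of $\mathcal I$ and is smooth.

There, define $\zeta$ by $\nabla\zeta=\nabla v/\varpi_c$. Then $\Delta\zeta=-\varpi'T$, where $T=y^2-\varpi/\varpi_c\ge\Theta$. The Bochner formula gives
\begin{align*}
\tfrac12\Delta\Theta&=|\nabla^2\zeta|^2-\varpi''\varpi_cy^2T+\frac{c\,\varpi'^2y^2}{\varpi_c}-\varpi'\nabla\zeta\cdot\nabla\Theta\\
&\ge\tfrac13\varpi'^2T^2+b_\delta y^2\Theta-|\varpi'|y|\nabla\Theta| .
\end{align*}
Let $\eta$ be a standard cutoff function on $B_R$, equal to $1$ on $B_{R/2}$. At a positive maximum of $\eta^2\Theta$ we have $|\nabla\Theta|=2\Theta|\nabla\eta|/\eta$ and $\Delta\Theta\le C\Theta/(R\eta)^2$. Hence
\[
|\varpi'|y|\nabla\Theta|\le\tfrac13\varpi'^2T^2+Cy^2/(R\eta)^2 .
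\]
Since $\Theta\le y^2$, we conclude that $\eta^2\Theta\le C/(b_\delta R^2)$. Let $R\to\infty$, and then $c,\delta\to0$.
\end{proof}

\section{Quoted results}\label{app:tools}

\begin{prop}[\cite{FCS}]\label{prop:FCS}
Let $\cV$ be a smooth function on a connected non-compact Riemannian manifold. Then $-\Delta-\cV\ge0$ on compactly supported functions if and only if $\Delta\phi+\cV\phi=0$ has a positive solution. In particular, the inequality $-\Delta-\cV\geq 0$ passes to covers. If a complete simply connected surface satisfies $-\Delta+K\ge0$, then it is not conformal to the disk.
\end{prop}

\begin{prop}[\cite{CY}]\label{prop:CY}
Let $v>0$ be harmonic on a relatively compact geodesic ball $B_r(x)$ of a surface, on which $K\ge-C_0r^{-2}$. Then $r|\nabla v(x)|\le C(C_0)v(x)$.
\end{prop}

\begin{prop}[cf.\ \cite{Maggi}]\label{prop:GMT}
Let $\phi>0$ and $h$ be smooth on an open subset of $\RR^3$. Local minimizers of $\cA$ are compact under $L^1_{\rm loc}$ convergence and have smooth embedded boundaries. If $|\nabla\log\phi|+|h|\le C_0/r$ and $|\nabla^2\log\phi|+|\nabla h|\le C_0/r^2$ on $B_r(x)$, then the boundary has $|A|\le C(C_0)/r$ in $B_{r/2}(x)$.
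\end{prop}
The last assertion follows by the usual blow-up argument, since area-minimizing boundaries in $\RR^3$ are planes.

\begin{prop}[\cite{CLi}]\label{prop:Herglotz}
Every positive solution of $\Delta v=4v$ on $\RR^3$ has the form $\int_{S^2}e^{2e\cdot x}d\mu(e)$ for a finite positive measure $\mu$.
\end{prop}

\begin{prop}[\cite{FKS,STV,TTV}]\label{prop:degenerate}
Let $s>0$, let $\mathsf A$ be a H\"older continuous, symmetric, uniformly elliptic matrix, and let $c$ be H\"older continuous. Let $v\ge0$ be a finite energy solution of $\Div(y_3^s\mathsf A\nabla v)=y_3^scv$ in a half-ball $\{|y|<1,\ y_3>0\}$, with the natural boundary condition on $\{y_3=0\}$. Then on smaller half-balls $v$ satisfies the Harnack inequality and $C^{1,\gamma}$ estimates up to $\{y_3=0\}$, for some $\gamma>0$. Moreover $\mathsf A\nabla v\cdot e_3=0$ on $\{y_3=0\}$.
\end{prop}

\end{document}
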